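# Full replica symmetry breaking in every Ising mixed $p$-spin glass at low temperature, and the Parisi measure of the Gardner phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhou proved that, below the Gardner temperature, the Parisi measure of the zero-field Ising pure $p$-spin model has support $\{0\}\cup[q,q^*]$. We prove that the support contains an interval for every mixed $p$-spin Ising model, in every external field, at all sufficiently low temperatures and at zero temperature. We also find the exact order of the density near overlap $1$. For all zero-field pure models with $p\ge3$, and for an explicit class of mixtures, we determine the form of the whole measure. In the Gardner phase it consists of exactly three atoms and a strictly positive smooth density. At zero temperature it consists of two atoms and such a density. The proofs rest on a new covariance identity and use no computer assistance.

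## 1. Introduction

### 1.1 Setting

Let $\xi(s)=\sum_{k\ge2}c_ks^k$ have nonnegative coefficients, not all zero, and radius of convergence greater than $1$. Let $H_N$ be the centered Gaussian field on $\{-1,1\}^N$ with covariance $N\xi(\sigma\cdot\sigma'/N)$. For $h\ge0$, the Gibbs weights are $\exp\beta(H_N(\sigma)+h\sum_i\sigma_i)$.

Fix $\beta\in(0,\infty]$. An *order parameter* is a nondecreasing, right-continuous, integrable function $\gamma:[0,1)\to[0,\infty)$ with $\gamma\le\beta$. Let $\Phi$ solve

$$\partial_s\Phi=-\tfrac12\xi''(s)\big(\Phi_{xx}+\gamma(s)\Phi_x^2\big),\qquad \Phi(1,x)=\beta^{-1}\log(2\cosh\beta x),$$

where $\Phi(1,x)=|x|$ if $\beta=\infty$. The Parisi functional is

$$\mathcal P(\gamma)=\Phi(0,h)-\tfrac12\int_0^1s\,\xi''(s)\gamma(s)\,ds .$$

Its minimum is the limit of $(\beta N)^{-1}\mathbb E\log Z_N$, or the ground state energy if $\beta=\infty$ [T, Pa, AC3]. It is convex and has a unique minimizer $\gamma_\beta$ [AC2, CHL].

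Define the measure $\nu_\beta$ by $\nu_\beta([0,s])=\gamma_\beta(s)$, and let $q^*=\sup\operatorname{supp}\nu_\beta$. For $\beta<\infty$, the Parisi measure is the probability measure $\mu_\beta=\nu_\beta/\beta$. As in [Z2], *full replica symmetry breaking* (FRSB) means that the support contains a nondegenerate interval.

### 1.2 Previous results

**Pure models.** Let $\xi=s^p$, $p\ge3$ and $h=0$. Zhou [Z1, Z2] proved Gardner's prediction [G]: there are $0<\beta_1^p<\beta_2^p<\infty$ such that

- $\mu_\beta=\delta_0$ for $\beta\le\beta_1^p$;
- $\mu_\beta$ has two support points for $\beta_1^p<\beta\le\beta_2^p$;
- $\operatorname{supp}\mu_\beta=\{0\}\cup[q,q^*]$ with $0<q<q^*<1$ for $\beta_2^p<\beta<\infty$.

The proof is computer-assisted. It leaves open whether $q$ and $q^*$ carry atoms. It does not address positivity of the density, zero temperature, mixtures or external fields.

**The Sherrington–Kirkpatrick (SK) model.** Zhou [Z3] proved FRSB near the critical temperature. Lopatto proved it throughout the low-temperature phase, for $h=0$ in [L1] and for $h>0$ in [L2]. The second paper also gives a positive density, atoms at both endpoints, and $\mu_\beta(\{q^*\})>3/8$. For $h=0$, H.-B. Chen [C] proved that $1-q^*$ is of order $\beta^{-2}$ and that $\nu_\infty$ has support $[0,1)$; see also [O].

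**General mixtures.** Auffinger, Chen and Zeng [ACZ] proved that $\nu_\infty$ has infinitely many support points. Hence the number of support points of $\mu_\beta$ tends to infinity with $\beta$. This does not give an interval, nor an infinite support at any finite $\beta$. Aronow and Lopatto [AL] constructed mixtures of lowest degree $4$ with any prescribed finite number of steps of replica symmetry breaking.

### 1.3 New results

We write $f\asymp g$ if $f/g$ lies between two positive constants that depend only on $\xi$ and $h$.

**Theorem 1 (all mixtures, all fields).** *For every $\xi$ and $h$ there are $\varepsilon>0$ and $\beta_0,K<\infty$ such that the following hold for all $\beta\in[\beta_0,\infty]$.*

1. *$q^*>1-\varepsilon$. If $\beta<\infty$ then $1-q^*\asymp\beta^{-2}$, and if $\beta=\infty$ then $q^*=1$.*
2. *The model is FRSB. More precisely, $\gamma_\beta$ is smooth on $[1-\varepsilon,q^*)$, and on this interval*
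$$\gamma_\beta(s)\asymp(1-s)^{-1/2},\qquad \gamma_\beta'(s)\asymp(1-s)^{-3/2}.$$
3. *If $\beta<\infty$, then $\sqrt2-1-K/\beta\le\mu_\beta(\{q^*\})\le\frac12+K/\beta$.*

Part 2 proves, up to constants, the scaling law predicted for the SK model in [PT, Pk]. To our knowledge it is new even for that model.

For the second theorem, let $p$ be the lowest degree occurring in $\xi$, and assume

$$p\ge3,\qquad 4\,\xi'\xi'''\le(p-1)(\xi'')^2\quad\text{on }(0,1).\tag{H}$$

Condition (H) holds for every pure model with $p\ge3$. It also holds for every mixture with $p\ge4$ whose degrees lie between $p$ and $(p-2)^2+1$; see §7. By [AL], some condition beyond $p\ge3$ is needed.

**Theorem 2 (the whole measure).** *Assume (H) and $h=0$.*

1. *For each $\beta<\infty$, either $\mu_\beta=\delta_0$, or $\operatorname{supp}\mu_\beta=\{0,q^*\}$ with $q^*>0$, or*
$$\mu_\beta=w_0\delta_0+w_1\delta_q+\rho(s)\mathbf 1_{[q,q^*]}(s)\,ds+w_2\delta_{q^*}.\tag{1}$$
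*In (1), $0<q<q^*<1$, $w_0,w_1>0$, $w_2>4/21$, and $\rho$ is smooth and strictly positive on the closed interval $[q,q^*]$.*
2. *There are $0<\beta_1<\beta_2\le\beta_3<\infty$ such that the first case holds exactly for $\beta\le\beta_1$, the second holds for $\beta_1<\beta\le\beta_2$, and (1) holds for $\beta_3<\beta<\infty$.*
3. *At zero temperature,*
$$\nu_\infty=w_0\delta_0+w_1\delta_q+\rho(s)\mathbf 1_{[q,1)}(s)\,ds,$$
*where $0<q<1$, $w_0,w_1>0$, and $\rho$ is smooth and strictly positive on $[q,1)$.*

Neither proof uses the theorem of [Z2]. Combining that theorem with Theorem 2 gives the following.

**Corollary.** *For the zero-field pure $p$-spin model with $p\ge3$, the Parisi measure has the form (1) exactly when $\beta_2^p<\beta<\infty$.*

We do not prove that one can take $\beta_2=\beta_3$ for mixtures. For pure models this fact is Zhou's, and only the Corollary uses it.

**Method and credit.** We exclude gaps through the third derivative of the self-consistency function, following [Z3, L1, Z2, L2]. The variables $z,j,n$ and the zero-field pointwise inequalities of §3 come from [L1, C, Z2], and we include short proofs. The use of unimodality in Proposition 6 is adapted from [Z2]. The main new ingredients are the identity of Proposition 5, the resulting bounds in Propositions 6 and 7, and Lemma 10.

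## 2. Preliminaries

We use the clock $t=\xi'(s)\in[0,T]$, where $T=\xi'(1)$, and write $s(t)$ for the inverse function. Put $m(t)=\gamma(s(t))$ and $U(t,x)=\Phi(s(t),x)$. Dots denote $t$-derivatives. Primes denote $x$-derivatives, except on $\xi$ and $\gamma$. Then

$$\dot U=-\tfrac12(U''+mU'^2),$$

an equation that no longer involves $\xi$. Set

$$B=U',\qquad C=U'',\qquad C_0=C(t,0),\qquad dX_t=m(t)B(t,X_t)\,dt+dW_t,\quad X_0=h,$$

where $W$ is a Brownian motion. Inside $\mathbb E$, functions are evaluated at $(t,X_t)$. Put $Q=\mathbb EB^2$ and $\chi=\mathbb EC$. A *moment* is the expectation of a polynomial in $B$ and its $x$-derivatives.

We use three standard facts. See [AC1, JT1, JT2] and [L2, §2] for $\beta<\infty$, and [CHL, §2] and [C, §3] for $\beta=\infty$.

**(F1) Regularity.** The function $U(t,\cdot)$ is even, convex and $1$-Lipschitz. For $T'<T$, the function $B$ and all its $x$-derivatives are bounded and continuous on $[0,T']\times\mathbb R$. If $\beta<\infty$, one may take $T'=T$. If $\beta_k\to\beta$ and $m_k\to m$ in $L^1$, these functions converge locally uniformly on $[0,T']\times\mathbb R$, with uniform bounds. Hence all moments converge at each $t<T$.

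**(F2) Itô's formula.** Every moment is locally Lipschitz on $[0,T)$. Its derivative is almost everywhere of the form (a moment) $+\ m\cdot$(a moment). In particular,

$$\dot Q=\mathbb EC^2,\qquad \dot\chi=-m\dot Q,\qquad \ddot Q=\mathbb EC'^2-2m\,\mathbb EC^3,$$

$$\tfrac d{dt}\mathbb EC'^2-2m\tfrac d{dt}\mathbb EC^3=J:=\mathbb E\big[C''^2-12mCC'^2+6m^2C^4\big].$$

**(F3) Optimality.** Let $m$ be the minimizer. Let $\Sigma$ be the support of $\nu_\beta$ in the clock $t$, and put $f(t)=\int_0^t(Q-s)$. Every point of $\Sigma$ maximizes $f$ on $[0,T]$. Hence

$$Q=s,\qquad \dot Q\le\dot s\qquad\text{on }\Sigma\cap(0,T).$$

If $\beta<\infty$, then $\sup\Sigma<T$. If $\beta=\infty$, then $T$ also maximizes $f$.

**Notation.** Fix $t\in(0,T)$. Changing $m$ at the single point $t$ affects neither $U$ nor $X$. So in formulas at time $t$ we allow $m$ to denote any *admissible value*, meaning any number in $[m(t-),m(t)]$. Since $X_t$ has full support, $\mathbb EC^2$, $\mathbb EC^3$ and $\mathbb EC'^2$ are positive. Define

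$$z=-\frac{C'}{2C},\qquad a=mC,\qquad j=z'-a,\qquad \langle F\rangle=\frac{\mathbb E[C^2F]}{\mathbb EC^2},$$

$$Y=\langle z^2\rangle,\qquad M=\langle z'\rangle-3Y,\qquad \kappa=\langle a\rangle-2Y,\qquad D=\frac{J}{2\dot Q}-2\kappa^2 .$$

On an interval where $m$ is constant, (F2) gives

$$\tfrac d{dt}\log\dot Q=-2\kappa,\qquad \tfrac{d^2}{dt^2}\log\dot Q=2D.\tag{2}$$

**Reduction to step functions.** The *step case* is the case where $\beta<\infty$ and $m$ takes finitely many values. Any order parameter, with an admissible value at $t$, is a limit as in (F1) of step cases that take this value near $t$. The quantities $Y$, $M$, $\kappa$, $D$, $\langle C\rangle$ and $\langle zB\rangle$ are rational functions of moments, with powers of $\mathbb EC^2$ as denominators. Thus non-strict inequalities among these quantities, $\dot Q$, $\chi$, and values of $B$ and $C$ need only be proved in the step case.

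## 3. Pointwise inequalities

In this section we are in the step case. We use the following maximum principle. Suppose $u$ is bounded and solves $\partial_\tau u=\frac12u''+bu'+cu+\varsigma$, where $b$ is Lipschitz in $x$, $c$ is bounded and $\varsigma\ge0$. If $u\ge0$ initially, then $u\ge0$ at later times. For odd $u$, the same holds on the half-line $x\ge0$.

With $\tau=T-t$, we have $\partial_\tau C=\frac12C''+mBC'+aC$. Comparison with multiples of $e^{\pm K\tau}\operatorname{sech}^2\beta x$ shows that $C\cosh^2\beta x$ is bounded above and away from $0$. Differentiating the equation and using induction shows that each $(\partial_x^kC)\cosh^2\beta x$ is bounded. So $z$ and all its $x$-derivatives are bounded.

**Lemma 3.** *For $x\ge0$ we have $j\ge0$, $\;zj-j'\ge0$ and $j'+2zj\ge0$.*

*Proof.* Let $\mathcal D=\partial_\tau-\frac12\partial_x^2-(mB-2z)\partial_x$. On each step,

$$\mathcal D(u')=(\mathcal Du)'-(a+2j)u',\qquad \mathcal D(uv)=u\mathcal Dv+v\mathcal Du-u'v'.$$

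The equation for $C$ gives $\mathcal Da=a^2-4az^2$ and $\mathcal Dz=2az$. Using $a'=-2az$, we get

$$\mathcal Dj=-(a+2j)j,\qquad \mathcal Dj'=2azj-(2a+6j)j',\qquad \mathcal D(zj)=(a-2j)zj-(a+j)j'.$$

Therefore

$$\mathcal D(zj-j')=-(a+5j)(zj-j')+3zj^2,$$

$$\mathcal D(j'+2zj)=-(4a+8j)(j'+2zj)+12(a+j)zj .$$

At $t=T$ we have $j=(\beta-m)C$, which satisfies the three inequalities. When $m$ drops by $d$ as $\tau$ increases, the three quantities increase by $dC$, $3dzC$ and $0$ respectively. The maximum principle first gives $j\ge0$, and hence $z\ge0$ for $x\ge0$. It then gives the other two inequalities. ∎

We record some consequences for $x\ge0$. Since $(z-mB)'=j$, we have $z\ge mB\ge0$. The function $z$ is nondecreasing. It is a convex function of $B$, because $z'/C=m+j/C$ is nondecreasing. Also $\dot C_0=C_0\,j(t,0)\ge0$. Thus

$$C\le C_0,\qquad C_0\text{ is nondecreasing in }t.\tag{3}$$

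Next, $\partial_\tau B-\frac12B''=mBC\ge0$ for $x\ge0$. So $B(t,x)\ge\mathbb E\tanh\beta(x+\sqrt\tau G)$, where $G$ is a standard Gaussian. In particular $B(t,\infty)=1$. Put

$$\ell=\ell(t)=\sqrt{T-t}+1/\beta .$$

Then $B(t,\ell)\ge\tanh(1)\,\mathbb P(G\ge-1)-\mathbb P(G<-1)$, which gives

$$B(t,\ell)\ge\tfrac13,\qquad C_0\ge1/(3\ell).\tag{4}$$

Convexity of $z$ in $B$ gives $C_0=2\int_0^1z\,dB\ge z'(0)/C_0$. Also $z'(0)\ge mC_0$. Finally, $z'\sqrt C=(a+j)\sqrt C$ is nonincreasing because $j'\le zj$. Hence

$$m\le C_0,\qquad z'^2C\le C_0^5.\tag{5}$$

We turn to the law of $X_t$. Write its symmetrized density as $e^{mU-V}$. Let $V_0$ be the function $V$ for the same $m$ and $h=0$. Put

$$n=V'+z-mB,\qquad n_0=V_0'+z-mB,\qquad r=n_0-n,\qquad g=V_0''.$$

By the forward equation, $e^{-V}$ solves the heat equation on each step. When $m$ jumps up by $d$, the function $V$ increases by $dU$. On the first step,

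$$V'=\frac xt-\frac ht\tanh\frac{hx}t .$$

The function $V'-x/t$ and its $x$-derivatives are bounded when $t$ stays away from $0$. To see this, put $\psi=e^{x^2/2t-V}$. For times $u<t$ in one step,

$$\psi(t,x)=\sqrt{u/t}\;\mathbb E\,\psi\big(u,\,ux/t+\sqrt{u(t-u)/t}\;G\big).$$

Bounds of the form $|\partial_x^k\psi|\le K_k\psi$ hold on the first step. They survive both this averaging and the jumps.

**Lemma 4.** *For $x\ge0$,*

$$g\ge1/t,\qquad g'\le0,\qquad g'+2zg\ge0,\qquad n_0\le x/t+z,\qquad 0\le r\le h/t,\qquad r'\ge0 .$$

*Proof.* The claims hold on the first step. A jump adds $dC$ to $g$ and leaves $g'+2zg$, $n_0$ and $r$ unchanged. So jumps preserve the claims.

On a step, let $\mathcal F=\partial_t-\frac12\partial_x^2+V_0'\partial_x$. The heat equation gives $\mathcal FV_0'=0$ and $\mathcal Fg=-g^2$. Therefore

$$\mathcal F(g-1/t)=-(g+1/t)(g-1/t),\qquad \mathcal Fg'=-3gg'.$$

This proves the first two claims, and hence $n_0\ge0$.

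Since $\mathcal F+\mathcal D=-\partial_x^2+(n_0+z)\partial_x$ and $\mathcal DB=2zC$, we have

$$\mathcal FB=(n_0+z)C,\qquad \mathcal Fz=n_0z'+az+(zj-j')\ge0 .$$

Put $\Delta=g'+2zg$ and $\Theta=x/t+z-n_0=x/t+mB-V_0'$. Then

$$\mathcal F\Delta=-(3g+2z')\Delta+4zg(g+z')+2g\,\mathcal Fz,\qquad \mathcal F\Theta=-\Theta/t+mB/t+a(n_0+z).$$

This proves the third and fourth claims.

Finally, let $\mathcal F_h=\partial_t-\frac12\partial_x^2+V'\partial_x$. Then

$$\mathcal F_hr=-gr,\qquad \mathcal F_h\Big(\frac ht-r\Big)=-g\Big(\frac ht-r\Big)+\frac ht\Big(g-\frac1t\Big),\qquad \mathcal F_hr'=-(g+V'')r'-g'r .$$

These equations give the claims about $r$. ∎

## 4. The covariance identity

We average only even functions. So in the step case, $\langle\cdot\rangle$ is integration against the probability density $\omega\propto C^2e^{mU-V}$. This density has Gaussian tails, and $-\omega'/\omega=S:=n+3z$. Thus, for smooth odd $u$ with $u,u'$ of polynomial growth,

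$$\langle u'\rangle=\langle uS\rangle.\tag{6}$$

Write $[F_1,F_2]$ for the covariance under $\omega$. Put $\bar a=\langle a\rangle$, $\bar j=\langle j\rangle$ and $y=Y-\kappa$. The definitions and (6) with $u=z$ give

$$M=\langle zn\rangle,\qquad \bar a=2Y+\kappa,\qquad \bar j=y+M.\tag{7}$$

Define

$$A=mC_0-a,\qquad Z=z^2-A,\qquad R=\tfrac12Z-j,\qquad H=n^2-V''.$$

Then $A'=2az$, $Z'=2zj$ and $R'=zj-j'$. So $A$, $Z$ and $R$ are nondecreasing in $|x|$, and $A,Z\ge0$. Two functions that are nondecreasing in $|x|$ have nonnegative covariance. The inequality $\langle Z\rangle\ge0$ reads

$$mC_0\le3Y+\kappa.\tag{8}$$

**Proposition 5.** *In the step case, for every $h$,*

$$D=(y+M)\big(y-\tfrac M2\big)+\big[\tfrac32A+\tfrac54Z,\,H\big]+\tfrac52[R,zn]+[A,R]+\tfrac18[Z-R,Z-R]+\tfrac{15}8[R,R].\tag{9}$$

*Proof.* Up to additive constants,

$$a=-A,\qquad z^2=A+Z,\qquad j=\tfrac12Z-R.$$

We will write each average of a product as a product of means plus a covariance, and then use these relations.

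Since $C''/C=4z^2-2(a+j)$,

$$D=\langle8z^4-32az^2-8jz^2+5a^2+4aj+2j^2\rangle-2(\bar a-2Y)^2 .$$

Hence

$$\begin{aligned}D={}&3\bar a^2+4\bar a\bar j+2\bar j^2-24\bar aY-8\bar jY\\&+45[A,A]+42[A,Z]+\tfrac92[Z,Z]+12[A,R]+6[Z,R]+2[R,R].\end{aligned}\tag{10}$$

The function $\eta=\omega C^{-3/2}$ satisfies $\eta'=-n\eta$. Since $n'=V''+j$, we get $\eta''=(H-j)\eta$. Integrating by parts twice gives

$$\langle FH\rangle=\big\langle F''-6zF'+F(9z^2-3z'+j)\big\rangle.$$

Subtracting $\langle F\rangle$ times the case $F=1$, we obtain

$$[F,H]=\langle F''-6zF'\rangle+[F,\,12A+8Z+2R].$$

We apply this with $F=A$ and $F=Z$. Direct differentiation gives

$$A''-6zA'=2a(a+j-8z^2),\qquad Z''-6zZ'=2j(a+j-5z^2)-2zR'.$$

By (6), $\langle zR'\rangle=[R,zS-z']=[R,\,zn+4A+\frac52Z+R]$. The results are

$$[A,H]=2\bar a(\bar a+\bar j-8Y)+30[A,A]+23[A,Z]+4[A,R],\tag{11}$$

$$[Z,H]+2[R,zn]=2\bar j(\bar a+\bar j-5Y)+6[A,Z]+\tfrac72[Z,Z]+4[A,R]+5[Z,R].\tag{12}$$

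Subtract $\frac32$ times (11) and $\frac54$ times (12) from (10). The right side becomes

$$\bar j\big(\tfrac92Y-\tfrac32\bar a-\tfrac12\bar j\big)+[A,R]+\tfrac18[Z,Z]-\tfrac14[Z,R]+2[R,R].$$

By (7), this proves (9). ∎

The next two propositions hold for every $\beta\le\infty$, every order parameter and every admissible value. We prove them in the step case, which suffices by §2.

**Proposition 6 (zero field).** *Let $h=0$ and $0<t<T$. Then $M\ge0$ and*

$$D\ge y^2+\tfrac14Y\big(y+\tfrac1t\big)-\tfrac14\kappa^2.\tag{13}$$

*If $m$ is constant on $[0,t]$, then also*

$$\kappa\le\tfrac25mC_0+\tfrac1{15t}.\tag{14}$$

*Proof.* Here $n=n_0$. By Lemmas 3 and 4, the functions $zn$, $n^2$ and $-V''$ are nondecreasing in $|x|$. So $M\ge0$, and (9) gives

$$D\ge(y+M)\big(y-\tfrac M2\big)+\tfrac54[z^2,n^2].$$

We claim that $[z^2,n^2]\ge\frac45Y\langle n^2\rangle$. For $x\ge0$, both $z$ and $n$ are convex functions of $B$ that vanish at $0$. For $n$, this holds because $n'/C=(g+j)/C$ is nondecreasing. So $\varphi_1=(z/B)^2$ and $\varphi_2=(n/B)^2$ are nondecreasing in $|x|$. Let $\langle\cdot\rangle_k$ denote the average tilted by $B^{k}$. Positivity of covariances gives

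$$\langle z^2n^2\rangle=\langle B^4\rangle\langle\varphi_1\varphi_2\rangle_4\ge\langle B^4\rangle\langle\varphi_1\rangle_4\langle\varphi_2\rangle_4\ge\langle B^4\rangle\langle\varphi_1\rangle_2\langle\varphi_2\rangle_2=\frac{\langle B^4\rangle}{\langle B^2\rangle^2}\,Y\langle n^2\rangle .$$

The density of $B$ under $\omega$ is $\omega/C$. Its logarithmic $x$-derivative is $-(n+z)$, so the law of $B$ is symmetric and unimodal. Such a law is a mixture of centered uniform laws, and therefore $\langle B^4\rangle\ge\frac95\langle B^2\rangle^2$. This proves the claim.

We have two lower bounds for $Y\langle n^2\rangle$. Cauchy–Schwarz gives $Y\langle n^2\rangle\ge M^2$. Equation (6) with $u=n$ gives $\langle n^2\rangle+3M\ge1/t+\bar j$, so $Y\langle n^2\rangle\ge Y(y+1/t-2M)$. Averaging these bounds with weights $\frac34$ and $\frac14$ yields

$$D\ge y^2+\tfrac14Y\big(y+\tfrac1t\big)+\tfrac14(M-\kappa)^2-\tfrac14\kappa^2 .$$

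This proves (13).

For (14), choose the approximating step functions to be constant on $[0,t]$ as well. Then $V''=1/t$. Put $b=mB$. By (6),

$$\langle zS\rangle=\bar a+\bar j,\qquad\langle bS\rangle=\bar a,\qquad\langle S^2\rangle=1/t+3\bar a+4\bar j .$$

Apply $u^2\ge uS/3-S^2/36$ with $u=z$ and with $u=b$. This gives

$$5Y+\langle b^2\rangle\ge\tfrac32\bar a+\bar j-\tfrac1{6t}.$$

For $x\ge0$ we have $(a+b^2)'=-2a(z-b)\le0$. Hence $mC_0\ge\bar a+\langle b^2\rangle\ge\frac52\kappa-\frac1{6t}$, which is (14). ∎

**Proposition 7 (any field).** *There is $K=K(T,h)$ such that, for $t\in[T/2,T)$ and $L=1+\sqrt Y$,*

$$C_0/K\le\dot Q/\chi\le\langle C\rangle\le C_0\le KL,\tag{15}$$

$$\langle z(z-mB)\rangle-KL\le M\le Y+KL,\tag{16}$$

$$Y^2-K(1+|\kappa|)L^3\le D\le K(1+C_0^4).\tag{17}$$

*Proof.* The constant $K$ may change from line to line. By Lemma 4, for $x\ge0$,

$$(x-h)/t+(z-mB)\le n\le n_0\le x/t+z.\tag{18}$$

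So $xn\ge(x^2-h^2)/(2t)$ for all $x$. Since $\langle xS\rangle=1$ and $xz\ge0$, we get $\langle x^2\rangle\le2t+h^2$. Hence $n_0$ and $S$ have $L^2(\omega)$-norm at most $KL$. Multiplying (18) by $z$ and averaging gives (16).

*Proof of (15).* Let $\pi$ be the probability density proportional to $\omega/C$, so that $\pi[C]=\dot Q/\chi$. Integration by parts gives $\pi[x(n+z)]=1$, and so $\pi[xz]\le1+h^2/(2t)$. Since $z$ is nondecreasing, $C\ge C_0e^{-2xz}$. Jensen's inequality now gives $\pi[C]\ge C_0/K$.

The next two inequalities in (15) follow from Cauchy–Schwarz and (3). Finally, $\int C\,dx=2$, so

$$C_0/K\le\langle C\rangle\le2\sup\omega\le\int|\omega'|\,dx=\langle|S|\rangle\le KL .$$

*Lower bound in (17).* We estimate the terms of (9). The first term equals

$$Y^2+\tfrac12M(Y-M)+\kappa^2-\kappa(2Y+M/2).$$

Since $-KL\le M\le Y+KL$, it is at least $Y^2-K(1+|\kappa|)L^3$.

Let $F=\frac32A+\frac54Z$, so that $0\le F\le\frac32z^2$. Write

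$$H=(n_0^2-g+r^2)+r'-2n_0r,\qquad zn=zn_0-zr .$$

The functions $n_0^2-g+r^2$ and $zn_0$ are nondecreasing in $|x|$, so they contribute nonnegative covariances. Since $r'\ge0$ and $|r|\le K$,

$$[F,r']\ge-\langle F\rangle\langle r'\rangle=-\langle F\rangle\langle rS\rangle\ge-KL^3 .$$

Let $\sigma$ denote standard deviation under $\omega$. By Cauchy–Schwarz,

$$2[F,n_0r]+\tfrac52[R,zr]\le KL\big(\sigma(A)+\sigma(Z-R)+\sigma(R)\big).$$

By (8), $\sigma(A)\le mC_0\le3Y+\kappa$. The other two contributions are absorbed by the last two terms of (9), at a cost of $KL^2$. This proves the lower bound.

*Upper bound in (17).* By (5) and (15),

$$\langle z'^2\rangle\le C_0^5\langle1/C\rangle=C_0^5\,\chi/\dot Q\le KC_0^4.$$

Equation (6) with $u=z^3$, together with (18), gives $\langle z^4\rangle\le\langle z^2z'\rangle+K\langle|z|^3\rangle$. Hence $\langle z^4\rangle\le K(1+C_0^4)$. The bound follows from $2D\le\langle(4z^2-2z')^2+6a^2\rangle$ and $0\le a\le z'$. ∎

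## 5. From the inequalities to the measure

From now on $m$ is the minimizer. Put

$$\lambda(t)=\frac{\xi'''(s(t))}{2\,\xi''(s(t))^2}\ge0,\qquad\text{so that}\qquad\tfrac d{dt}\log\dot s=-2\lambda .$$

Call $t\in(0,T)$ *good* if, for every admissible value at $t$,

$$\kappa=\lambda\quad\Longrightarrow\quad D+\dot\lambda>0 .$$

The next lemma follows the scheme of [L2]. The smoothness argument goes back to [AC1].

**Lemma 8.** *Let $t_*>0$. Suppose that every point of $[t_*,T)$ is good and that $I=\Sigma\cap[t_*,T)$ is nonempty. Then $I$ is an interval. If its endpoints satisfy $t_1<t_2$, the following hold.*

*(a) On $[t_1,t_2)$, the function $m$ agrees with a smooth function $\hat m$ defined on $I$. With the value $\hat m$, at every point of $I$,*

$$\dot Q=\dot s,\qquad\kappa=\lambda,\qquad \langle C\rangle\,\tfrac d{dt}\hat m=D+\dot\lambda>0 .$$

*(b) If $m$ is constant on some interval $(t_1-\delta,t_1)$, then $m$ jumps at $t_1$.*

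*(c) Let $\beta<\infty$ and $w=\mu_\beta(\{q^*\})$. At $t_2$, with the value $\hat m(t_2)=\beta(1-w)$,*

$$C_0=\beta,\qquad\chi=\beta(1-q^*),\qquad z-mB=wz,\qquad w=\frac{Y+M-\lambda}{3Y+M}.$$

*Proof.* Let $\Psi=\log(\dot Q/\dot s)$. Where $m$ is constant, (2) gives $\dot\Psi=2(\lambda-\kappa)$ and $\ddot\Psi=2(D+\dot\lambda)$.

Suppose $(u,v)$ is a gap of $\Sigma$ with $u,v\in I$. By (F3), $\Psi\le0$ at $u$ and $v$, and $\int_u^v(\dot Q-\dot s)=0$. So $\Psi$ attains its maximum over $[u,v]$ at an interior point. There $\dot\Psi=0$ and $\ddot\Psi\le0$, which contradicts goodness. Thus $I$ is an interval.

(a) On $I$ we have $Q=s$, so $\dot Q=\dot s$. By (F2), almost everywhere on $I$,

$$m=\hat m:=\frac{\mathbb EC'^2-\ddot s}{2\,\mathbb EC^3}.$$

By right-continuity, this holds everywhere on $[t_1,t_2)$. If all moments are of class $C^k$ on $I$, then so is $\hat m$, and by (F2) all moments are of class $C^{k+1}$. So $\hat m$ is smooth.

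The definition of $\hat m$ says that $\kappa=\lambda$. Differentiating $\mathbb EC'^2-2\hat m\,\mathbb EC^3=\ddot s$ gives

$$2\,\mathbb EC^3\;\tfrac d{dt}\hat m=J-\tfrac{d^3s}{dt^3}=2\dot Q\,(D+\dot\lambda).$$

(b) Suppose there is no jump. Then $\Psi(t_1)=0$, $\dot\Psi(t_1-)=0$ and $\ddot\Psi(t_1-)>0$. So $\ddot f=\dot Q-\dot s>0$ just to the left of $t_1$. Since $\dot f(t_1)=0$, we get $f>f(t_1)$ there. This contradicts (F3).

(c) On $[t_2,T)$ we have $m=\beta$, so $U(t_2,\cdot)=U(T,\cdot)+\frac\beta2(T-t_2)$. Hence, at $t_2$,

$$C=\beta(1-B^2),\qquad z=\beta B,\qquad a=(1-w)z'.$$

The claims follow from $Q(t_2)=q^*$, $\langle a\rangle=2Y+\lambda$ and $\langle z'\rangle=3Y+M$. ∎

**Lemma 9.** *Let $\beta\ge1$ and $t\in[T/2,T)$. If $m\le m_*$ on $[0,t)$, then $\dot Q(t)\ge c\,\ell(t)^{-2/3}$, where $c=c(T,h,m_*)>0$. Consequently, $\sup\Sigma=T$ when $\beta=\infty$.*

*Proof.* Let $\mathcal E$ be the Girsanov density of $X$ on $[0,t]$ with respect to Brownian motion started at $h$. The drift is bounded by $m_*$, so $\mathcal E^{-3}$ has Brownian expectation at most $e^{6m_*^2T}$. Hölder's inequality gives

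$$\mathbb E\,C(t,h+W_t)^{3/2}\le e^{3m_*^2T/2}\,\dot Q(t)^{3/4}.$$

The density of $h+W_t$ is bounded below on $[0,\ell]\subset[0,\sqrt T+1]$. By Jensen's inequality and (4),

$$\int_0^\ell C^{3/2}dx\ge\ell^{-1/2}B(t,\ell)^{3/2}\ge3^{-3/2}\ell^{-1/2}.$$

This proves the bound.

Now let $\beta=\infty$, and suppose that $m$ is constant near $T$. Then $\dot Q\to\infty$ as $t\uparrow T$, so $\dot f=Q-s$ is strictly increasing near $T$. Since $Q\le1=s(T)$, we get $\dot f<0$ near $T$. So $T$ does not maximize $f$, contrary to (F3). ∎

## 6. Proof of Theorem 1

Constants depend only on $\xi$ and $h$, and we take $\beta\ge1$. On $[T/2,T]$ we have $\dot s\asymp1$ and $1-s\asymp T-t$, and $\lambda,\dot\lambda$ are bounded.

**Step 1: times near $T$ are good.** By (4) and (15), $1+\sqrt Y\ge C_0/K\ge1/(3K\ell)$. So $Y$ is large when $\ell$ is small. By (17), there are $t_*\in[T/2,T)$ and $\beta_0$ such that, for $t\ge t_*$ and $\beta\ge\beta_0$,

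$$C_0\ge1,\qquad Y\ge C_0^2/K,\qquad\text{and}\qquad D+\dot\lambda\ge Y^2/2\ \text{ whenever }\kappa=\lambda.\tag{19}$$

In particular, every point of $[t_*,T)$ is good. We now fix $t_*$, and we will enlarge $\beta_0$ as needed.

**Step 2: the top interval has length bounded below.** The function $x+\frac12\int_t^Tm$ solves the same equation as $U$ and has smaller terminal data. So $U(0,h)\ge h+\frac12\int_0^Tm$. Therefore

$$h+\tfrac12\int_0^T(1-s)\,m\,dt\le\mathcal P(\gamma_\beta)\le\mathcal P(0)\le h+\sqrt T+\log2 .$$

Since $m$ is nondecreasing, this gives $m(t)\le K(T-t)^{-2}$ for $t\ge T/2$.

Let $t_2=\sup\Sigma$. If $\beta<\infty$, then $m=\beta$ on $[t_2,T)$, so $T-t_2\le K\beta^{-1/2}$ for large $\beta$. If $\beta=\infty$, then $t_2=T$ by Lemma 9. So for large $\beta_0$ the set $I=\Sigma\cap[t_*,T)$ is nonempty. By Lemma 8 it is an interval.

Let $t_1=\min I$. On $[0,t_1)$ we have $m\le m(t_*)\le K$. By Lemma 9 and (F3),

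$$c\,\ell(t_1)^{-2/3}\le\dot Q(t_1)\le\dot s(t_1)\le K.$$

So $\ell(t_1)$ is bounded below by a positive constant. For large $\beta_0$, so is $T-t_1$. We can therefore choose $\varepsilon$, and then $\beta_0$, so that $s(t_1)<1-\varepsilon<q^*$ for all $\beta\ge\beta_0$.

**Step 3: scaling.** Work on $I$ with the value $m=\hat m$ of Lemma 8. Since $\dot Q=\dot s\asymp1$, (15) gives $C_0\asymp\langle C\rangle\asymp1/\chi$.

The equation $\kappa=\lambda$ reads $m\langle C\rangle=2Y+\lambda$. Together with $m\le C_0$ and (19), it gives $Y\asymp C_0^2$ and $m\asymp C_0$. Then Lemma 8(a), (17) and (19) give $\dot m\asymp C_0^3$. Thus

$$m\asymp C_0\asymp\chi^{-1},\qquad\dot m\asymp\chi^{-3},\qquad-\tfrac d{dt}\chi^2=2m\chi\dot s\asymp1 .$$

If $\beta=\infty$, then $\chi\to0$ as $t\uparrow T$, by (4).

If $\beta<\infty$, then Lemma 8(c) gives $\beta(1-q^*)=\chi(t_2)\asymp1/\beta$. Hence $1-q^*\asymp\beta^{-2}$ and $\chi(t_2)^2\asymp T-t_2$.

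In both cases, integration gives $\chi^2\asymp T-t\asymp1-s$ on $I$. This proves parts 1 and 2.

**Step 4: the top atom.** Let $\beta<\infty$ and work at $t_2$, where $Y\asymp\beta^2$. Put $\theta=M/Y$. By (16) and Lemma 8(c),

$$w-K/\beta\le\theta\le1+K/\beta,\qquad w=\frac{1+\theta}{3+\theta}+O(\beta^{-2}).$$

The upper bound on $\theta$ gives $w\le\frac12+K/\beta$. The lower bound gives $w\ge\frac{1+w}{3+w}-K/\beta$, and hence $(1+w)^2\ge2-K/\beta$. This proves part 3. ∎

## 7. Proof of Theorem 2

Put $P=p-1$. We first check the examples of (H).

For $\xi=s^p$, the inequality in (H) reads $4(p-2)\le(p-1)^2$, that is, $(p-3)^2\ge0$.

For a mixture, let $\mathsf k$ take the value $k-1$ with probability proportional to $kc_ks^{k-1}$. Then

$$\frac{\xi'\xi'''}{(\xi'')^2}=\frac{\mathsf E[\mathsf k(\mathsf k-1)]}{(\mathsf E\mathsf k)^2}.$$

If the degrees lie between $p$ and $(p-2)^2+1$, then $(\mathsf k-P)(\mathsf k-(P-1)^2)\le0$. Hence

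$$\mathsf E[\mathsf k(\mathsf k-1)]\le P(P-1)\big(\mathsf E\mathsf k-(P-1)\big)\le\tfrac P4(\mathsf E\mathsf k)^2,$$

which is (H).

Now assume (H) and $h=0$. Then $Q(0)=0$, and $s(t)$ is strictly concave.

**The origin is an isolated atom.** The set $\Sigma$ is nonempty, by Lemma 9 if $\beta=\infty$. Suppose $t_0=\min\Sigma>0$. On $(0,t_0)$ we have $m=0$, so $\ddot Q\ge0$. Then $Q-s$ is strictly convex on $[0,t_0]$ and vanishes at both ends. Hence $f(t_0)<f(0)$, contrary to (F3). So $0\in\Sigma$.

Near $0$, $\dot Q$ is bounded while $\dot s\to\infty$. So $Q<s$ just to the right of $0$, and $0$ is isolated in $\Sigma$. In particular $m_0:=m(0)>0$.

If $\Sigma\neq\{0\}$, let $t_1$ be its smallest positive point.

**Lemma 10.** *We have $m_0\,t_1\,C(t_1,0)>P$.*

*Proof.* Let $q=s(t_1)$. By (F3), $Q(t_1)=q$ and $\int_0^{t_1}Q=\int_0^{t_1}s$. Therefore

$$\int_0^{t_1}t\,\dot Q\,dt=t_1q-\int_0^{t_1}s\,dt=\xi(q)\le\frac{q\,\xi'(q)}p=\frac{t_1}p\int_0^{t_1}\dot Q\,dt .$$

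So the probability density on $(0,1)$ proportional to $u\mapsto\dot Q(t_1u)$ has mean at most $1/p$.

Suppose the lemma fails. Put $\Lambda=4P/5$ and $\varphi(u)=u^{-2/15}e^{-\Lambda u}$. By (2), (3) and (14),

$$\frac d{du}\log\dot Q(t_1u)\ge-\Lambda-\frac2{15u}.$$

So $\dot Q(t_1u)/\varphi(u)$ is nondecreasing. With $I_k=\int_0^1u^k\varphi(u)\,du$, it follows that $I_1/I_0\le1/p$.

On the other hand, integration by parts gives $\frac{13}{15}I_0=\Lambda I_1+e^{-\Lambda}$. Since $\Lambda\ge8/5$, expanding the exponential gives

$$e^{\Lambda}I_1\ge\int_0^1u^{13/15}e^{8(1-u)/5}du\ge\frac{15}{28}\Big(1+\frac{24}{43}+\frac{24^2}{43\cdot58}+\frac{24^3}{43\cdot58\cdot73}+\frac{24^4}{43\cdot58\cdot73\cdot88}\Big).$$

The bracket exceeds $1+0.558+0.230+0.075+0.020=1.883>28/15$. So $e^\Lambda I_1>1$. Since $P\ge2$,

$$\frac{I_0}{I_1}<\frac{15}{13}(\Lambda+1)=\frac{12P+15}{13}\le P+1=p .$$

This is a contradiction. ∎

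**Every $t\in[t_1,T)$ is good.** Take an admissible value with $\kappa=\lambda$, and put $c=t\lambda$. Condition (H) says that $c\le P/8$. By (8), (3) and Lemma 10,

$$3ty+4c=t(3Y+\kappa)\ge t\,mC_0>P\ge8c.$$

Hence

$$ty>\tfrac43c,\qquad tY>\tfrac73c.\tag{20}$$

Now (13) gives

$$t^2D>\tfrac{16}9c^2+\tfrac7{12}c\big(1+\tfrac43c\big)-\tfrac14c^2=\tfrac{83}{36}c^2+\tfrac7{12}c .$$

The power series $\xi''$ has nonnegative coefficients, so $s\xi'''/\xi''$ is nondecreasing. Equivalently, $\xi''''\ge(\xi''')^2/\xi''-\xi'''/s$. Also $s\xi''\ge2\xi'=2t$, because $p\ge3$. Therefore

$$-\dot\lambda=\frac{(\xi''')^2}{(\xi'')^4}-\frac{\xi''''}{2(\xi'')^3}\le2\lambda^2+\frac{\lambda}{s\xi''}\le\frac{2c^2+c/2}{t^2}.$$

Since $83/36>2$ and $7/12>1/2$, we conclude that $D+\dot\lambda>0$.

**Parts 1 and 3.** If $\Sigma\ne\{0\}$, apply Lemma 8 with $t_*=t_1$. It shows that $\Sigma\setminus\{0\}$ is a point or an interval. For $\beta=\infty$, this set is $[t_1,T)$ by Lemma 9.

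In the interval case, Lemma 8(a) gives the smooth, strictly positive density. Lemma 8(b) gives the atom at $q=s(t_1)$. For $\beta<\infty$, Lemma 8(c), (20) and $M\ge0$ give

$$w_2=\frac{Y-\lambda+M}{3Y+M}>\frac{\frac47Y+M}{3Y+M}\ge\frac4{21}.$$

**Part 2.** By convexity of $\mathcal P$, the measure $\delta_0$ is optimal exactly when the function $f$ computed from $m\equiv\beta$ is nonpositive [JT2]. For $m\equiv\beta$ we have $Q(t)=Q_1(\beta^2t)$, where $Q_1$ is continuous, increasing and independent of $\beta$. So the set of $\beta$ with $\mu_\beta=\delta_0$ has the form $(0,\beta_1]$.

If $\mu_\beta\ne\delta_0$, then Lemma 10 and the bounds $m_0,C_0\le\beta$ give $t_1>2/\beta^2$. Since $t_1<T$, we get $\beta_1>0$. By Theorem 1 and part 1, the form (1) holds for all large $\beta$. This gives $\beta_3$ and shows that $\beta_1<\infty$.

As $\beta\downarrow\beta_1$, joint continuity of the Parisi functional and uniqueness of its minimizer give $\mu_\beta\to\delta_0$ weakly. Under (1), however, $\mu_\beta$ gives mass more than $4/21$ to a point $q^*$ with $\xi'(q^*)>2/\beta^2$. So (1) fails on some interval $(\beta_1,\beta_2]$. By part 1, $\mu_\beta$ has exactly two support points there. ∎

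## References

- [AC1] A. Auffinger, W.-K. Chen, On properties of Parisi measures, *Probab. Theory Related Fields* 161 (2015).
- [AC2] A. Auffinger, W.-K. Chen, The Parisi formula has a unique minimizer, *Comm. Math. Phys.* 335 (2015).
- [AC3] A. Auffinger, W.-K. Chen, Parisi formula for the ground state energy in the mixed $p$-spin model, *Ann. Probab.* 45 (2017).
- [ACZ] A. Auffinger, W.-K. Chen, Q. Zeng, The SK model is infinite step replica symmetry breaking at zero temperature, *Comm. Pure Appl. Math.* 73 (2020).
- [AL] P. M. Aronow, P. Lopatto, Replica symmetry breaking at arbitrary depth, arXiv:2609.05317.
- [C] H.-B. Chen, FRSB in the SK spin glass: convergence to full-interval support at zero temperature, arXiv:2607.18032.
- [CHL] W.-K. Chen, M. Handschy, G. Lerman, On the energy landscape of the mixed even $p$-spin model, *Probab. Theory Related Fields* 171 (2018).
- [G] E. Gardner, Spin glasses with $p$-spin interactions, *Nuclear Phys. B* 257 (1985).
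- [JT1] A. Jagannath, I. Tobasco, A dynamic programming approach to the Parisi functional, *Proc. Amer. Math. Soc.* 144 (2016).
- [JT2] A. Jagannath, I. Tobasco, Some properties of the phase diagram for mixed $p$-spin glasses, *Probab. Theory Related Fields* 167 (2017).
- [L1] P. Lopatto, Full replica symmetry breaking in the Sherrington–Kirkpatrick model, arXiv:2607.11756.
- [L2] P. Lopatto, Parisi measure of the Sherrington–Kirkpatrick model with external field, arXiv:2610.00127.
- [O] OpenAI, Full support of the zero-temperature Sherrington–Kirkpatrick order parameter, preprint (2026), github.com/openai/math.
- [Pa] D. Panchenko, The Parisi formula for mixed $p$-spin models, *Ann. Probab.* 42 (2014).
- [Pk] S. Pankov, Low-temperature solution of the Sherrington–Kirkpatrick model, *Phys. Rev. Lett.* 96 (2006).
- [PT] G. Parisi, G. Toulouse, A simple hypothesis for the spin glass phase of the infinite-ranged SK model, *J. Physique Lett.* 41 (1980).
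- [T] M. Talagrand, The Parisi formula, *Ann. of Math.* 163 (2006).
- [Z1] Y. Zhou, On the Gardner transition in the Ising pure $p$-spin glass, preprint (2024).
- [Z2] Y. Zhou, On the Gardner transition in the Ising pure $p$-spin glass II, arXiv:2608.06523.
- [Z3] Y. Zhou, Existence of full replica symmetry breaking for the Sherrington–Kirkpatrick model at low temperature, preprint (2025).
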